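\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\p{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}
\title{Solving the inverse scattering problem on a surface by using
low energies and domains of influence at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\let\thefootnote\relax\footnotetext{MSC classes: 35R30, 58J50}}

{\em Abstract.}
We study inverse scattering for the wave equation on a surface with
asymptotically conic ends. The metric is not known on any open set, and
it approaches the cone only at a polynomial rate. We show that the
scattering matrix at all energies determines the surface up to isometry.
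This holds for all short range metrics when the cone angles are at least
$2\pi$, and for all classical short range metrics when no cone angle has
the form $2\pi/N$ with an integer $N \ge 2$. In particular, a short range
wave speed in the plane is determined. We recover the asymptotics of the
metric from the low energy limit, and then the surface from the domains
of influence associated with functions on the circles at infinity.

\section{Introduction}

Let $c$ be a smooth positive function on $\R^2$ such that, for some
$\rho>1$ and all multi-indices $\gamma$,
\begin{equation}\label{eq:speed}
|\p^\gamma (c(x)-1)| \le C_\gamma (1+|x|)^{-\rho-|\gamma|},
\end{equation}
and consider the wave equation $\p_t^2u - c(x)^2\Delta u=0$. A time
harmonic wave of frequency $\lambda>0$ behaves at infinity like
\[
r^{-1/2}\big(e^{-i\lambda r}a_-(\theta)+e^{i\lambda r}a_+(\theta)\big),
\qquad x=re^{i\theta},
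\]
and the map $S(\lambda):a_-\mapsto a_+$ is called the scattering matrix.
The inverse scattering problem asks whether $S(\lambda)$, $\lambda>0$,
determines $c$. Its geometric version asks whether the scattering matrix
determines a manifold with asymptotically conic ends, see \cite{SB2,SB3}.

If the medium is known outside a compact set, the question reduces to an
inverse boundary value problem, and this is solved by the boundary
control method \cite{Be,BK}. Under (\ref{eq:speed}) there is no place
where the medium is known. We solve the problem in dimension two, in two
steps.

The first step is to recover the asymptotics of the metric. In
dimensions three and higher, Joshi and S\'a Barreto \cite{JS} obtain
them from the singularities of the kernel of $S(\lambda)$. These
singularities give integrals over lines far from the origin. In the
plane such integrals do not suffice, since $(x_1+ix_2)^{-N}$, $N\ge2$,
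integrates to zero over every line that misses the origin \cite{He}. We
show that the missing information is contained in the limit
$\lambda\to0$. It is carried by pairs of waves that rotate in opposite
directions. We choose these waves so small on compact sets that the
unknown interior does not affect the leading term.

The second step is to recover the surface. We use the idea of Oksanen
\cite{Ok}, who attached a domain of influence to each continuous function
$\tau$ on the boundary of a compact manifold. The data determine the
projection of the constant function to such a domain, and hence its
volume. The points of a simple manifold are then found by varying $\tau$
and using the order of functions. Here $\tau$ is a function on the
circles at infinity. In the Euclidean plane the corresponding domain is
\[
M(\tau)=\{x;\ x\cdot\omega+\tau(\omega)>0
\text{ for some unit vector } \omega\}.
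\]
Its volume is infinite, so we work with the projection to $L^2(M(\tau))$
itself. The waves sent from infinity do not fill this space, because
Helgason's support theorem fails without rapid decay. The first step
supplies the decay, and we prove the support theorem that is needed by an
energy estimate modulo polynomials in time.

Let us compare with earlier work. S\'a Barreto \cite{SB1} proved that
the scattering matrix at all energies determines an asymptotically
hyperbolic manifold. With the conic problem in view, he proved a support
theorem for metrics that are warped products near infinity \cite{SB2}.
Isozaki and Lassas \cite{IL} treat very general ends, but assume that
the ends where the measurement is made are already known to be
isometric. The result of \cite{JS} concerns only asymptotics and
excludes surfaces. At a single energy, potentials on surfaces with
Euclidean ends are determined under very fast decay \cite{GST}, while
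there are transparent potentials of Schwartz class in the plane
\cite{GN}. To our knowledge, uniqueness was not known for surfaces with
unknown ends of polynomial decay and no symmetry, even for wave speeds
with $c-1$ in the Schwartz class. We make no assumption on the topology,
on trapping or on conjugate points.

Several of our tools are familiar. The weighted estimates are of the type
used by Kato \cite{Ka} and Burq \cite{Bu}, and the multiplier in Lemma
\ref{lem:compact} is the scaling field of Morawetz \cite{Mo}. Unique
continuation from infinity and across null hypersurfaces is studied under
pseudoconvexity conditions in \cite{ASS,IK}. The description of a
manifold as the spectrum of an algebra generated by distance functions
comes from the work of Belishev, see \cite{BD}.

\section{Main results}

Let $Y$ be a finite disjoint union of circles $\R/2\pi\alpha\Z$, where
$\alpha>0$ depends on the component. We call $2\pi\alpha$ the cone angle
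of the component. On $(r_0,\infty)\times Y$ we put
$g_0=dr^2+r^2d\theta^2$ and $D=r\p_r$. A function $a$ belongs to $S^{-m}$
if $D^j\p_\theta^ka=O(r^{-m})$ for all $j$ and $k$. A tensor belongs to
$S^{-m}$ if its components in the frame $dr$, $r\,d\theta$ do. We write
$S^{-\infty}=\bigcap_m S^{-m}$ and $\N=\{1,2,\dots\}$.

\begin{definition}
A smooth, complete and connected Riemannian surface $(M,g)$ without
boundary is {\em asymptotically conic} if the complement of a compact set
is identified with $(r_0,\infty)\times Y$, and there $g-g_0\in S^{-\rho}$
for some $\rho>1$. The metric is {\em classical} if $g-g_0$ has an
asymptotic expansion in the powers $r^{-2},r^{-3},\dots$ with
coefficients smooth on $Y$ and remainders in the corresponding classes
$S^{-m}$.
\end{definition}

We extend $r$ to a smooth function $r\ge1$ on $M$, and write
$H=-\Delta_g$. Let $B^*$ be the space of functions $u$ for which
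$R^{-1}\int_{r<R}|u|^2dV_g$ is bounded for $R\ge1$. We write $u\simeq v$
if this quantity tends to zero for $u-v$ as $R\to\infty$. Let
$\mathcal N(\lambda)$ be the space of solutions of $(H-\lambda^2)u=0$ in
$B^*$. We use the following known results. For (S1) and (S2) see
\cite{Me,IL,IS2}, and \cite{IS1} for the absence of eigenvalues. The
result (T) is Tataru's theorem \cite{Ta}, see also \cite[Ch.~3]{KKL}.

\begin{itemize}
\item[(S1)] For $\lambda>0$ and $a_-\in L^2(Y)$ there is a unique
$u=P(\lambda)a_-\in\mathcal N(\lambda)$ such that
$u\simeq r^{-1/2}(e^{-i\lambda r}a_-+e^{i\lambda r}a_+)$ for some
$a_+\in L^2(Y)$. All elements of $\mathcal N(\lambda)$ have this form.
The scattering matrix is $S(\lambda):a_-\mapsto a_+$.
\item[(S2)] The operator $P(\lambda):L^2(Y)\to B^*$ is locally bounded
and weakly continuous in $\lambda$. The formula
$\mathcal Wa=(2\pi)^{-1/2}\int_0^\infty P(\lambda)a(\lambda)\,d\lambda$
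extends to a unitary map $L^2((0,\infty)\times Y)\to L^2(M)$, and
$H\mathcal W=\mathcal W\lambda^2$.
\item[(T)] If a smooth solution of $\p_t^2u+Hu=0$ vanishes on
$(-T,T)\times\Omega$, where $\Omega\subset M$ is open, then $u(0,x)=0$
whenever $d(x,\Omega)<T$.
\end{itemize}

Let $(M_1,g_1)$ and $(M_2,g_2)$ be asymptotically conic with the same
$Y$. We assume one of the following conditions.
\begin{itemize}
\item[(A)] $g_1-g_0$ and $g_2-g_0$ belong to $S^{-\rho}$, where
$\rho>\max(1,1/\alpha)$ for every cone angle $2\pi\alpha$.
\item[(B)] Both metrics are classical, and no cone angle is equal to
$2\pi/N$ with an integer $N\ge2$.
\end{itemize}
Condition (A) is automatic when all the cone angles are at least $2\pi$,
and in particular when the ends are asymptotically Euclidean.

\begin{theorem}\label{thm:main}
Suppose that (A) or (B) holds and that $S_1(\lambda)=S_2(\lambda)$ for
all $\lambda>0$. Then there is an isometry
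$\Phi:(M_1,g_1)\to(M_2,g_2)$ such that the $g_0$-distance from $x$ to
$\Phi(x)$ tends to zero as $x\to\infty$.
\end{theorem}

\begin{corollary}
Two wave speeds on $\R^2$ that satisfy (\ref{eq:speed}) and have the same
scattering matrix at all energies are equal.
\end{corollary}

Indeed, $c^2\Delta$ is the Laplacian of the metric $c^{-2}dx^2$. The map
$\Phi$ is then a conformal diffeomorphism of the plane, hence affine, and
it is asymptotic to the identity.

In Section \ref{sec:domains} we construct normal coordinates on the ends.
For $\tau\in C^\infty(Y)$ we also construct a function $b_\tau:M\to\R$,
which is a renormalized distance function from infinity. We define the
{\em domain of influence} by
\[
M(\tau)=\{x\in M;\ b_\tau(x)>0\}.
\]
We say that $u(t,x)$ {\em decays rapidly} on a subset of $\R\times M$ if
$r^N\nabla_{t,x}^ku$ is bounded on that set for all $N$ and $k$. The
following two theorems are proved in Sections \ref{sec:low} and
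\ref{sec:support}.

\begin{theorem}\label{thm:asymptotics}
Suppose that (A) or (B) holds and that $S_1(\lambda)=S_2(\lambda)$ for
all small $\lambda>0$. Then $g_1-g_2\in S^{-\infty}$ in the normal
coordinates.
\end{theorem}

\begin{theorem}\label{thm:support}
Let $(M,g)$ be asymptotically conic, let $\tau\in C^\infty(Y)$, and let
$F$ be in the domain of every power of $H$. If $u(t)=\cos(t\sqrt H)F$
decays rapidly on $\{|t|\le b_\tau(x)\}$, then $F=0$ on $M(\tau)$.
\end{theorem}

In Section \ref{sec:algebra} we combine them to show that the unitary
operator $\mathcal W_2\mathcal W_1^{-1}$ maps $L^2(M_1(\tau))$ onto
$L^2(M_2(\tau))$ for every $\tau$, and we deduce Theorem \ref{thm:main}.

The conclusion of Theorem \ref{thm:main} fails for $\rho=1$, see Example
\ref{ex:rho}. We do not know whether it holds for all short range metrics
when a cone angle is smaller than $2\pi$. The obstacle is described at
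the end of Section \ref{sec:low}.

\section{The domains of influence of infinity}\label{sec:domains}

In a narrow sector of an end, $x=re^{i\theta}$ is a Cartesian coordinate
for $g_0$.

\begin{lemma}\label{lem:normal}
Let $\tau\in C^\infty(Y)$. For large $r_1$ there is a diffeomorphism
$\gamma_\tau$ from $(r_1,\infty)\times Y$ onto the complement of a
compact set in $M$ such that
\begin{gather}
\gamma_\tau(r,\theta)-(r-\tau(\theta)-i\tau'(\theta))e^{i\theta}
\in S^{1-\rho},\label{eq:asymptote}\\
\gamma_\tau^*g=dr^2+r^2e^{2\psi}d\theta^2,\qquad
re^{\psi}-(r-\tau-\tau'')\in S^{1-\rho}.\label{eq:normal}
\end{gather}
The geodesic $\gamma_\tau(\cdot,\theta)$ depends only on $\theta$,
$\tau(\theta)$ and $\tau'(\theta)$. If $\tau=0$ and $g$ is classical,
then $\psi$ has an expansion in $r^{-2},r^{-3},\dots$.
\end{lemma}
\begin{proof}
Put $\gamma^0=(r-\tau-i\tau')e^{i\theta}$. The Cartesian Christoffel
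symbols $\Gamma$ of $g$ belong to $S^{-\rho-1}$. The curve
$\gamma=\gamma^0+v$ is a geodesic in $r$ if
\[
v(r)=-\int_r^\infty(s-r)\,\Gamma(\gamma(s))(\dot\gamma(s),\dot\gamma(s))\,ds.
\]
On a fixed large ball for the norm
$\sup_{r>r_1}(r^{\rho-1}|v|+r^\rho|\dot v|)$, the right-hand side is a
contraction with constant $O(r_1^{-\rho})$. Hence there is a unique
solution. Differentiating the equation in $r$ and $\theta$ gives
inductively $v\in S^{1-\rho}$. If $\tau=0$ and $g$ is classical,
iteration gives an expansion of $v$ in $r^{-1},r^{-2},\dots$. The map
$re^{i\theta}\mapsto\gamma(r,\theta)$ differs from the identity by a
bounded term whose derivative is $O(1/r)$. Thus it is a diffeomorphism
near infinity.

The speed $|\p_r\gamma|_g$ is constant in $r$ and tends to one.
Therefore
\[
\p_r\, g(\p_r\gamma,\p_\theta\gamma)=\tfrac12\p_\theta|\p_r\gamma|_g^2=0.
\]
As $\p_r\gamma^0=e^{i\theta}$ and
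$\p_\theta\gamma^0=i(r-\tau-\tau'')e^{i\theta}$, we have
$g(\p_r\gamma,\p_\theta\gamma)=O(r^{1-\rho})$. So this inner product
vanishes. Finally $re^\psi=|\p_\theta\gamma|_g$, which gives
(\ref{eq:normal}).
\end{proof}

The {\em normal coordinates} are those given by $\tau=0$. In them
$\psi\in S^{-\rho}$. They differ from the original Cartesian coordinates
by a term in $S^{1-\rho}$, and so they give the same scattering matrix.

On the range of $\gamma_\tau$ we define $b_\tau(\gamma_\tau(r,\theta))=r$.
As $|\nabla b_\tau|=1$ there, the formula
\[
b_\tau(x)=R-d(x,\{b_\tau\ge R\}),\qquad x\notin\{b_\tau\ge R\},
\]
extends $b_\tau$ to $M$ independently of large $R$. The extension is
proper and $1$-Lipschitz, and
\begin{equation}\label{eq:b}
b_{\tau+a}=b_\tau+a\quad (a\in\R),\qquad
b_\tau=r+\tau(\theta)+o(1)\quad (r\to\infty).
\end{equation}
A shortest path from $x$ to $\{b_\tau\ge R\}$ meets this set
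orthogonally. Hence for each $x$ there is a unit speed geodesic
$\gamma:[b_\tau(x),\infty)\to M$ that starts at $x$, satisfies
$b_\tau(\gamma(s))=s$, and coincides with some $\gamma_\tau(s,\theta)$
for large $s$. We call it a $\tau$-ray with direction $\theta$.

\begin{lemma}\label{lem:separate}
If $b_\tau(x)=b_\tau(x')$ for all $\tau\in C^\infty(Y)$, then $x=x'$.
\end{lemma}
\begin{proof}
Let $\gamma$ be a $0$-ray from $x$, with direction $\theta$. Choose
$\tau\le0$ that vanishes only at $\theta$. By (\ref{eq:b}),
$b_\tau(\gamma(s))-s\to0$. As $b_\tau$ is $1$-Lipschitz,
$b_\tau(x)\ge b_0(x)$, and therefore $b_\tau(x')\ge b_0(x')$.

Let $\gamma'$ be a $\tau$-ray from $x'$, with direction $\theta'$. Then
$b_0(\gamma'(s))-s\to-\tau(\theta')$, whence
$b_0(x')\ge b_\tau(x')-\tau(\theta')$. The two inequalities give
$\theta'=\theta$ and $b_\tau(x')=b_0(x')=b_0(x)$. Since
$\tau(\theta)=\tau'(\theta)=0$, the geodesics $\gamma$ and $\gamma'$
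coincide for large $s$. They are defined on the same interval, so $x=x'$.
\end{proof}

\begin{example}\label{ex:rho}
Let $M$ be the Euclidean plane and $\tau=\cos3\theta$. In the coordinates
$\gamma_\tau$ the metric is $dr^2+(r+8\cos3\theta)^2d\theta^2$, which
differs from $g_0$ by a term in $S^{-1}$. The change of coordinates
multiplies $a_\pm$ by $e^{\mp i\lambda\tau}$. The Euclidean scattering
matrix is a multiple of the antipodal map and
$\tau(\theta+\pi)=-\tau(\theta)$, so the scattering matrix is unchanged.
However, no rigid motion is asymptotic to $\gamma_\tau$.
\end{example}

\section{Weighted estimates on the ends}\label{sec:weights}

Consider the coordinates $\gamma_\tau$. On the ends we multiply functions
by $e^{\psi/2}$ without changing their names. The measure becomes
$r\,dr\,d\theta$, and
\begin{equation}\label{eq:H}
\begin{gathered}
H=r^{-2}(-D^2+L),\qquad L=-\p_\theta e^{-2\psi}\p_\theta+q,\\
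q=\tfrac12D^2\psi+\tfrac14(D\psi)^2
+e^{-2\psi}\big(\tfrac12\p_\theta^2\psi-\tfrac34(\p_\theta\psi)^2\big).
\end{gathered}
\end{equation}
Here $\psi,q\in S^{-1}$. We call $\tau$ {\em convex} if $\tau+\tau''\ge2$.
Any $\tau$ becomes convex when a large constant is added to it. For convex
$\tau$, (\ref{eq:normal}) gives $D\psi\ge1/r$ for large $r$. Hence a
positive function $p(r)$ with $-2\le Dp/p\le2/r$ satisfies
$D(pe^{-2\psi})\le0$, and so
\begin{equation}\label{eq:convex}
D(pL)\le Cp/r
\end{equation}
in the sense of quadratic forms on $L^2(Y)$.

Let $\zeta\in\R$, let $\phi(r)$ be real, and put
\[
\Psi=e^\phi u,\qquad G=r^2(H-\zeta)u,\qquad \sigma=D\phi,\qquad
Q=\zeta r^2+\sigma^2-D\sigma .
\]
Then $e^\phi G=-D^2\Psi+2\sigma D\Psi-Q\Psi+L\Psi$. We take the inner
product in $L^2(Y)$ with $2pD\Psi$ and integrate with respect to $dr/r$.
If $\tau$ is convex and $p$ is as above, then (\ref{eq:convex}) gives
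\begin{multline}\label{eq:multiplier}
\int\Big((Dp+4p\sigma)\norm{D\Psi}^2
+\big(D(pQ)-Cp/r\big)\norm{\Psi}^2\Big)\frac{dr}{r}\\
\le2\int p\,\norm{e^\phi G}\norm{D\Psi}\frac{dr}{r}.
\end{multline}
This requires that $u$ is supported where $r$ is large, and that the
boundary term $p(\norm{D\Psi}^2+Q\norm{\Psi}^2-(L\Psi,\Psi))$ tends to
zero along a sequence $r\to\infty$. We apply it only when both
coefficients on the left are positive.

In sums and suprema, $R$ runs through $1,2,4,\dots$. We define
\[
[u]_R=\Big(\int_{R\le r<2R}|u|^2r^{-2}dV_g\Big)^{1/2},\qquad
w_\beta(x)=x^\beta(1+x)^{-\beta-1/2}.
\]

\begin{lemma}\label{lem:carleman}
Let $\beta>0$ and $0<\delta<1$. There are $r_1,c,C>0$ with the following
property. If $\lambda>0$, $0<\kappa\le c\lambda$, and $u\in H^2_{loc}(M)$
is supported in $\{r>r_1\}$ and satisfies $u\simeq0$, then
\begin{equation}\label{eq:carleman}
\sup_R R^{-\delta}w_\beta(\kappa R)[u]_R
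\le C\sum_Rw_\beta(\kappa R)[r^2(H-\lambda^2)u]_R .
\end{equation}
\end{lemma}
\begin{proof}
Adding a constant to $r$ does not affect the claim, so we may use a
constant convex $\tau$. Let $\mathcal G$ be the sum in
(\ref{eq:carleman}), and assume that it is finite. Then
$(H-\lambda^2)u\in L^2(M)$, and elliptic regularity gives
$|\nabla u|\simeq0$. For $\Lambda\ge1/\kappa$ put
\begin{gather*}
X=\frac{\kappa^2r^2}{1+\kappa^2r^2},\qquad
\eta=1+\frac{r^2}{r^2+\Lambda^2},\\
p=(1-X)\eta,\qquad
\sigma=(\beta-r^{-\delta})(1-X)+\frac X2 .
\end{gather*}
We have $DX=2X(1-X)$ and $0\le D\eta\le2X$. Therefore $-2X\le Dp/p\le0$.
We can choose $\phi$ so that $D\phi=\sigma$ and $p^{1/2}e^\phi$ is
comparable to $w_\beta(\kappa r)$, uniformly in $\kappa$ and $\Lambda$.
The boundary term is then at most a constant times
$r\int_Y(|u|^2+|\nabla u|^2)d\theta$, which tends to zero along a
sequence. Also $\mathcal M=\sup_R[(1-X)^{1/2}D\Psi]_R$ is finite.

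Let $r_1^{-\delta}\le\beta/2$ and $\zeta=\lambda^2$. Then
\[
Dp+4p\sigma\ge p\,\big(2\beta(1-X)+D\eta/\eta\big),\qquad
D(p\lambda^2r^2)\ge2p\,(\lambda/\kappa)^2X .
\]
The function $\sigma^2-D\sigma$ is a polynomial in $r^{-\delta}$ and $X$.
At $X=0$ it equals $(\beta-r^{-\delta})^2-\delta r^{-\delta}$. Hence
\[
D\big(p(\sigma^2-D\sigma)\big)\ge p\,(\beta\delta r^{-\delta}-CX).
\]
For small $c$ and large $r_1$ we obtain
$D(pQ)-Cp/r\ge\frac12\beta\delta\,p\,r^{-\delta}$.

The right-hand side of (\ref{eq:multiplier}) is at most
$C\mathcal M\mathcal G$. Given $R$, we choose $\Lambda=\max(R,1/\kappa)$.
Then $Dp+4p\sigma$ is bounded below by a fixed multiple of $p$ on
$[R,2R]$. Thus $\mathcal M^2\le C\mathcal M\mathcal G$, and
$\mathcal M\le C\mathcal G$. The second term of (\ref{eq:multiplier}) now
gives (\ref{eq:carleman}).
\end{proof}

By duality we obtain solutions that are small on compact sets at low
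energies.

\begin{lemma}\label{lem:solve}
Let $\beta>0$. There are $\lambda_0,C>0$ with the following property. If
$0<\lambda<\lambda_0$ and $[r^2G]_R\le R^{-1/2}w_\beta(\lambda R)$ for
all $R$, then the equation $(H-\lambda^2)u=G$ has a solution on $M$ that
satisfies $[u]_R\le Cw_\beta(\lambda R)$ for all $R$.
\end{lemma}
\begin{proof}
Fix $0<\delta<\min(\beta,1/2)$ and put
$\tilde w(R)=\lambda^{-\beta}w_\beta(\lambda R)$. We claim that for small
$\lambda$ and all $\varphi\in C_c^\infty(M)$,
\begin{equation}\label{eq:global}
\sup_RR^{-\delta}\tilde w(R)[\varphi]_R
\le C\sum_R\tilde w(R)[r^2(H-\lambda^2)\varphi]_R .
\end{equation}
We apply Lemma \ref{lem:carleman} with $\kappa=c\lambda$ to a cut-off of
$\varphi$, and use interior elliptic estimates. This gives
(\ref{eq:global}) with an additional term $C\norm{\varphi}_{L^2(K)}$ on
the right, where $K$ is a fixed compact set.

Suppose that the claim is false. Then there are $\lambda_j\to0$ and
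$\varphi_j$ such that $\norm{\varphi_j}_{L^2(K)}=1$, the right-hand side
of (\ref{eq:global}) tends to zero, and the left-hand side is bounded. A
subsequence converges in $L^2_{loc}$ to a harmonic function
$\varphi\ne0$ with $[\varphi]_R\le CR^{\delta-\beta}$. This function
tends to zero at infinity, which contradicts the maximum principle.

As $\sum_RR^{\delta-1/2}<\infty$, the estimate (\ref{eq:global}) gives
\[
|(\varphi,G)_{L^2(M)}|\le\sum_R[\varphi]_R[r^2G]_R
\le C\sum_Rw_\beta(\lambda R)[r^2(H-\lambda^2)\varphi]_R .
\]
The Hahn--Banach theorem yields $u$ with
$[u]_R\le Cw_\beta(\lambda R)$ and
$((H-\lambda^2)\varphi,u)=(\varphi,G)$ for all $\varphi$.
\end{proof}

\section{The asymptotics of the metric from low energies}\label{sec:low}

We use the normal coordinates on both surfaces. With the convention of
Section \ref{sec:weights}, they identify functions on the ends of $M_1$
and $M_2$. Let $\chi(r)$ be a cut-off that is supported on the ends and
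equals one for large $r$. Let $J$ be multiplication by $\chi$, viewed as
a map from functions on $M_1$ to functions on $M_2$. We put
\[
\mathcal T=H_2J-JH_1=[H_2,\chi]+\chi r^{-2}(L_2-L_1),\qquad
h=\chi(\psi_1-\psi_2).
\]
Throughout this section we assume that $h\in S^{-m}$ for some $m\ge\rho$.
This is true for $m=\rho$. With $|u|_R=[u]_R+[r|\nabla u|]_R$,
integration by parts in $\theta$ gives
\begin{equation}\label{eq:Tbound}
|(\mathcal Tu_1,u_2)|\le C\sum_RR^{-m}|u_1|_R|u_2|_R .
\end{equation}

\begin{lemma}\label{lem:orthogonal}
If $S_1(\lambda)=S_2(\lambda)$, then $(\mathcal Tu_1,u_2)=0$ for all
$u_j\in\mathcal N_j(\lambda)$, $j=1,2$.
\end{lemma}
\begin{proof}
By (S1) there is $u_1'\in\mathcal N_2(\lambda)$ such that
$v=u_1'-Ju_1\simeq0$. We have $(H_2-\lambda^2)v=-\mathcal Tu_1$. Let
$\eta\in C_c^\infty(\R)$ equal one near zero, and put $\eta_R=\eta(r/R)$.
Then
\[
(\mathcal Tu_1,\eta_Ru_2)=-(v,[H_2,\eta_R]u_2).
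\]
The derivatives of $u_j$ belong to $B^*$ by elliptic regularity. Hence
the right-hand side tends to zero as $R\to\infty$. The left-hand side
tends to $(\mathcal Tu_1,u_2)$ since $m>1$.
\end{proof}

Fix $0<\epsilon\le1/4$ such that $\epsilon<1/\alpha$ for all the cone
angles. Consider one end, with angle $2\pi\alpha$. For
$k,l\in\alpha^{-1}\Z$ we write $\omega=l-k$ and
\begin{gather*}
h_\omega(r)=\int_0^{2\pi\alpha}h(r,\theta)e^{-i\omega\theta}d\theta,\\
I_{kl}(\lambda)=\int_0^\infty
\big(D^2h_\omega-(k+l)^2h_\omega\big)(r)\,
J_{|k|}(\lambda r)J_{|l|}(\lambda r)\,\frac{dr}{r},
\end{gather*}
where $J_\nu$ is the Bessel function. We call the pair $(k,l)$
{\em admissible} if $k\ne0$, $l\ne0$ and $|k|+|l|\ge m+1$.

\begin{lemma}\label{lem:born}
Suppose that $S_1(\lambda)=S_2(\lambda)$ for small $\lambda$. Then there
is $C>0$ such that, for all admissible pairs and all $\lambda>0$,
\[
|I_{kl}(\lambda)|\le C(1+|k|+|l|)^6\min(\lambda,1)^{m+\epsilon}.
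\]
\end{lemma}
\begin{proof}
As $|J_\nu|\le1$, it is enough to consider small $\lambda$. Put
\[
\beta_k=\min(|k|,m+1)-\epsilon .
\]
These numbers are positive and take finitely many values. Moreover
$\beta_k+\beta_l>m+\epsilon$.

Let $e_k=\chi J_{|k|}(\lambda r)e^{ik\theta}$ on the chosen end, and
$e_k=0$ elsewhere. We recall that
$|J_\nu(x)|\le C(1+\nu)^{1/2}w_\beta(x)$ for $0\le\beta\le\nu$ and
bounded $\beta$, and that $xJ_\nu'=\nu J_\nu-xJ_{\nu+1}$. The function
$J_{|k|}(\lambda r)e^{ik\theta}$ solves the Helmholtz equation on the
exact cone. Thus (\ref{eq:H}) gives, for $j=1,2$,
\begin{align*}
|r^2(H_j-\lambda^2)e_k|
&\le C(1+|k|)^3r^{-1}w_{\beta_k+\epsilon}(\lambda r)\\
&\le C(1+|k|)^3\lambda^\epsilon r^{-1/2}w_{\beta_k}(\lambda r).
\end{align*}
By Lemma \ref{lem:solve} and interior elliptic estimates, there is
$v_{j,k}$ such that $e_k+v_{j,k}\in\mathcal N_j(\lambda)$ and
\[
|e_k|_R+\lambda^{-\epsilon}|v_{j,k}|_R
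\le C(1+|k|)^3(1+\lambda R)w_{\beta_k}(\lambda R).
\]

For $1<m'<\beta_k+\beta_l$ we have
\begin{equation}\label{eq:sum}
\sum_RR^{-m'}(1+\lambda R)^2w_{\beta_k}(\lambda R)w_{\beta_l}(\lambda R)
\le C\lambda^{m'}.
\end{equation}
We apply Lemma \ref{lem:orthogonal} to $e_k+v_{1,k}$ and $e_l+v_{2,l}$.
Then (\ref{eq:Tbound}) and (\ref{eq:sum}) with $m'=m$ imply
\[
|(\mathcal Te_k,e_l)|\le C(1+|k|+|l|)^6\lambda^{m+\epsilon}.
\]
By (\ref{eq:H}),
\[
-r^2\mathcal T=2\p_\theta h\p_\theta+\tfrac12(D^2h+\p_\theta^2h)
\]
up to an operator of the same form with coefficients in $S^{-m-\rho}$ and
an operator with compactly supported coefficients. By (\ref{eq:sum}) with
$m'=m+\epsilon$, these two contribute at most
$C(1+|k|+|l|)^6\lambda^{m+\epsilon}$, and so does the removal of $\chi$
from $e_k$ and $e_l$. Since $4kl+\omega^2=(k+l)^2$, the remaining term is
$I_{kl}(\lambda)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asymptotics}]
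The Mellin transform $K_\omega(s)=\int h_\omega(r)r^{s}dr/r$ is
holomorphic for $\re s<m$. On each vertical line there, it decays faster
than any power of $|\omega|+|s|$. For an admissible pair and
$0<\re s<m$, Fubini's theorem gives
\begin{equation}\label{eq:mellin}
\int_0^\infty I_{kl}(\lambda)\lambda^{-s}\frac{d\lambda}{\lambda}
=A_{kl}(s)K_\omega(s),
\end{equation}
where
\[
A_{kl}(s)=\big(s^2-(k+l)^2\big)\int_0^\infty
J_{|k|}(x)J_{|l|}(x)x^{-s-1}dx .
\]
Write $\Sigma=|k|+|l|$ and $\nu=\big||k|-|l|\big|$. The
Weber--Schafheitlin formula \cite[\S13.41]{Wa} states that, for
$-1<\re s<\Sigma$,
\begin{equation}\label{eq:WS}
A_{kl}(s)=\frac{\big(s^2-(k+l)^2\big)\,\Gamma(s+1)}
{2^{s+1}\,\Gamma(\frac{s+\nu}2+1)\,\Gamma(\frac{s-\nu}2+1)}\cdot
\frac{\Gamma(\frac{\Sigma-s}2)}{\Gamma(\frac{\Sigma+s}2+1)} .
\end{equation}
In the strip $0<\re s<\Sigma$ it vanishes only at $s=|k+l|$ and at
$s\in\nu-2\N$. By Lemma \ref{lem:born}, the left-hand side of
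(\ref{eq:mellin}) is holomorphic for $0<\re s<m+\epsilon$. It is
$O((1+\Sigma)^6)$ on closed substrips. As $h$ is real, it is enough to
consider $\omega\ge0$.

{\em Suppose that (A) holds.} Fix $m_0$ with
$\max(1/\alpha,m-1)<m_0<m$, and consider the strip
$m_0\le\re s\le m+\epsilon/2$. We choose an admissible pair for each
$\omega$.
\begin{itemize}
\item If $\omega<m+1$, we take a fixed $k\ge m+1$ and $l=k+\omega$. Then
$\nu=\omega<m_0+2$ and $|k+l|>m+1$.
\item If $\omega\ge m+1$, then the integer $j=\alpha\omega$ is at least
two. We take $k=-\lfloor j/2\rfloor/\alpha$ and
$l=\lceil j/2\rceil/\alpha$. Then $\Sigma=\omega$ and
$\nu=|k+l|\le1/\alpha<m_0$.
\end{itemize}
In both cases $A_{kl}$ has no zeros in the strip, and $\nu$ ranges over a
finite set. By Stirling's formula, the first quotient in (\ref{eq:WS}) is
bounded below by a positive constant times $|s|^{-1/2}$. The modulus of
the second is comparable to $|\Sigma-s|^{-\re s-1}$. Hence $K_\omega$
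extends holomorphically to the strip, and
\[
|K_\omega(s)|\le C(1+\omega+|s|)^{C}
\]
there, with $C$ independent of $\omega$.

We apply the three lines theorem to $e^{(s-s_0)^2}K_\omega(s)$, using the
rapid decay on the line $\re s=m_0$. It shows that $K_\omega(s_0)$ decays
faster than any power of $\omega+|s_0|$, uniformly for
$m_0\le\re s_0\le m+\epsilon/3$. We move the contour in the Mellin
inversion formula to $\re s=m+\epsilon/3$ and sum over $\omega$. This
gives $h\in S^{-m-\epsilon/3}$ on each end. As $\epsilon$ is independent
of $m$, iteration gives $h\in S^{-\infty}$.

{\em Suppose that (B) holds.} Now $m\ge2$ is an integer and
$h-r^{-m}h^0(\theta)\in S^{-m-1}$ for a smooth function $h^0$. Thus
$K_\omega$ extends meromorphically across $s=m$, with residue
$-h^0_\omega$. By (\ref{eq:mellin}), $h^0_\omega=0$ as soon as
$A_{kl}(m)\ne0$ for one admissible pair with $l-k=\omega$. We find such a
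pair as follows.
\begin{itemize}
\item If $\omega\notin m+2\N$, we take $k\ge m+1$ and $l=k+\omega$.
\item If $\omega\in m+2\N$ and $\alpha=1$, we take the second pair used
for (A).
\item If $\omega\in m+2\N$ and $\alpha\ne1$, then $1/\alpha\notin\N$, and
so $\alpha\omega\ge2$. We take $k=-1/\alpha$ and $l=\omega-1/\alpha$.
Then $\Sigma=\omega$ and $\nu=|k+l|=\omega-2/\alpha\notin m+2\Z$.
\end{itemize}
Hence $h^0=0$, and $h\in S^{-\infty}$ by induction on $m$.
\end{proof}

The pairs with $k$ and $l$ of the same sign do not detect the terms
$r^{-m}\cos\omega\theta$ with $\omega\in m+2\N$. This is why waves of
opposite rotation are needed. If $\alpha=1/N$, then (\ref{eq:WS}) shows
that no admissible pair detects $r^{-N}\cos3N\theta$. For $N=1$ this is
the term in Example \ref{ex:rho}. For $N\ge2$ it is a short range term,
and our argument does not decide whether it is determined by the data.

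\section{Rapidly decaying waves on a domain of influence}
\label{sec:support}

Let $u$, $F$ and $\tau$ be as in Theorem \ref{thm:support}. We may assume
that $F$ is real. Choose $a>0$ so that $\tau+a$ is convex. In this
section we use the coordinates $\gamma_{\tau+a}$, and $r$ denotes
$b_\tau+a$ on the whole of $M$. Thus $u$ is even in $t$ and decays
rapidly on $\{|t|\le r-a\}$. We have to show that $F=0$ for $r>a$.

\begin{lemma}\label{lem:compact}
The function $F$ has compact support.
\end{lemma}
\begin{proof}
By (\ref{eq:H}), the function $v=r^{1/2}u$ solves
\[
\p_t^2v-\p_r^2v+r^{-2}\tilde Lv=0,\qquad \tilde L=L-1/4 .
\]
Let $N$ be a large integer, let $If(t)=\int_0^tf(t')dt'$, and put
\[
V=I^Nv,\qquad z(y,r,\theta)=V(ry,r,\theta),\quad -1\le y\le1 .
\]
Below, the constants $C$ are independent of $N$.

{\em An energy inequality.} The coefficients are independent of $t$. So
$V$ solves the same equation as $v$ up to a polynomial in $t$ of degree
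less than $N$. Let $D$ now act at fixed $y$, and let
$\mathcal L=-\p_y(1-y^2)\p_y$ be the Legendre operator. Changing
variables, we see that
\begin{equation}\label{eq:legendre}
D^2z-(2y\p_y+1)Dz+\mathcal Lz-\tilde Lz
\end{equation}
is a polynomial in $y$ of degree less than $N$. The operator in
(\ref{eq:legendre}) preserves the functions that are such polynomials.
Let $Z$ be the projection of $z$ to their orthogonal complement in
$L^2(-1,1)$. Then (\ref{eq:legendre}) with $Z$ in place of $z$ is again
such a polynomial, and so it is orthogonal to $DZ$.

We use the inner product of $L^2((-1,1)\times Y)$, and define
\[
E(r)=p\,\big(\norm{DZ}^2+(\mathcal LZ,Z)-(\tilde LZ,Z)\big),
\qquad p=1-1/r .
\]
Note that $\int_{-1}^1f\,(2y\p_y+1)f\,dy=f(1)^2+f(-1)^2\ge0$ and
$(\mathcal LZ,Z)\ge N^2\norm Z^2$. Together with (\ref{eq:convex}), these
give
\begin{equation}\label{eq:DE}
DE\ge r^{-1}(\mathcal LZ,Z)-(D(p\tilde L)Z,Z)\ge r^{-1}\norm Z^2
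\end{equation}
for large $N$ and $r\ge r_1$, where $r_1$ is independent of $N$. At
$r=r_1$ we have $|z|+|\p_\theta z|\le Cr_1^N/N!$. Therefore
\begin{equation}\label{eq:Elower}
E(r_1)\ge-C(r_1^N/N!)^2 .
\end{equation}

{\em The energy at infinity.} The $L^2(M)$-norm of $u(t)$ is bounded.
Hence the integral of $v^2\,dt\,dr\,d\theta$ over
$\{R<r<2R,\ r-a<t<r\}$ is $O(R)$. The energy flux of $u$ through each
outgoing cone $t=r-s$, $0<s<a$, is bounded by the total energy. This flux
controls the integral of $(\p_tv+\p_rv+O(1/r)v)^2$ over the cone.
Consequently $(\p_tv+\p_rv)^2$ is integrable over
$\{r>r_1,\ r-a<t<r\}$. Averaging over $R<r<2R$, we find a sequence
$r=r_j\to\infty$, independent of $N$, on which
\begin{equation}\label{eq:slab}
\int_{r-a}^r\int_Y\big(v^2+r(\p_tv+\p_rv)^2\big)\,d\theta\,dt\le C .
\end{equation}

The projection $z\mapsto Z$ commutes with $D$ and $\mathcal L$, and
$\tilde L\ge-C$. Hence $E\le\norm{Dz}^2+2(\mathcal Lz,z)$ for large $N$.
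We have $Dz=r(\p_tV+\p_rV)-(r-t)\p_tV$, and $V$ is even or odd in $t$.
It follows that
\[
E(r)\le C\int_0^r\int_Y\big(r(\p_tV+\p_rV)^2+(r-t)(\p_tV)^2\big)
\,d\theta\,dt .
\]
Here
\[
\p_tV=I^{N-1}v,\qquad
\p_tV+\p_rV=I^N(\p_tv+\p_rv)+\frac{t^{N-1}}{(N-1)!}\,v|_{t=0}.
\]
For fixed $N$, rapid decay shows that the values of $v$ and its
derivatives on $0\le t\le r-a$ contribute $o(1)$ as $r\to\infty$. On an
interval of length $a$, the $N$-fold integral has norm at most $a^N/N!$
in $L^2$. By (\ref{eq:slab}),
\[
\limsup_{j\to\infty}E(r_j)\le C\big(a^{N-1}/(N-1)!\big)^2 .
\]
We put $a_1=2\max(a,r_1)$, and combine this with (\ref{eq:DE}) and
(\ref{eq:Elower}) to get
\begin{equation}\label{eq:Zsmall}
\int_{r_1}^\infty\norm Z^2\,\frac{dr}{r^2}\le C(a_1^N/N!)^2 .
\end{equation}

{\em The limit $N\to\infty$.} We have $\p_y^Nz=r^Nv(ry,r,\theta)$. By
Rodrigues' formula for the Legendre polynomial $P_N$,
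\[
\int_{-1}^1v(ry,r,\theta)(1-y^2)^Ndy
=(2/r)^NN!\int_{-1}^1Z\,P_N\,dy .
\]
As $|P_N|\le1$, (\ref{eq:Zsmall}) shows that the left-hand side is
$O(2^{-N})$ in $L^2_{loc}$ on $\{r>4a_1\}$. We divide it by
$\int_{-1}^1(1-y^2)^Ndy$, which is at least $1/(N+1)$. The quotient
converges locally uniformly to $v(0,r,\theta)$. Hence $F=0$ for $r>4a_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:support}]
Assume that $F\ne0$, and let $a_*$ be the maximum of $r$ on $\supp F$.
Suppose that $\delta=a_*-a>0$. Put $s=t-r+a_*$. For $t\ge0$, the wave $u$
vanishes on $\{s\le0\}$ by finite speed of propagation, and it decays
rapidly on $\{s\le\delta\}$. Let $\eta(s)$ be smooth, equal to one for
$s\le\delta/2$ and to zero for $s\ge\delta$. For $\mu\ge1$ and large $r$
define
\[
V(r,\theta)=\int_0^\infty e^{-\mu t}\eta(s)u(t,r,\theta)\,dt .
\]
The function $(\p_t^2+H)(\eta u)$ is supported in
$\{\delta/2\le s\le\delta\}$. Hence, for every $N$ and uniformly in $\mu$,
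\begin{align*}
|V|+|\nabla V|&\le C_Nr^{-N}e^{-\mu(r-a_*)},\\
|(H+\mu^2)V|&\le C_Nr^{-N}e^{-\mu(r-a_*+\delta/2)}.
\end{align*}

We use (\ref{eq:multiplier}) with $\zeta=-\mu^2$, $p=1$ and
$\phi=\mu(r-a_*-r^{-1/2})+\frac12\log r$. Then $\sigma\ge1$ and
\[
Q=\mu^2\big(r^{1/2}+\tfrac14r^{-1}\big)+\tfrac34\mu r^{-1/2}+\tfrac14 .
\]
So $DQ-C/r\ge1$ for $r\ge r_1$, where $r_1$ is independent of $\mu$. Let
$\chi_1(r)$ vanish for $r<r_1$ and equal one for $r>2r_1$. With
$2\epsilon=\min(\delta/2,(2r_1)^{-1/2})$ we obtain
\[
\int\norm{e^\phi\chi_1V}^2\frac{dr}r
\le C\int\norm{e^\phi r^2(H+\mu^2)(\chi_1V)}^2\frac{dr}r
\le Ce^{-4\epsilon\mu}.
\]
Therefore, in $L^2_{loc}$ on $\{r>\epsilon^{-2}\}$,
\[
e^{\mu(r-a_*)}V=\int_0^\delta e^{-\mu s}\eta(s)\,u(s+r-a_*,r,\theta)\,ds
=O(e^{-\epsilon\mu}),\qquad\mu\to+\infty .
\]

If a continuous function $f$ satisfies
$\int_0^\delta e^{-\mu s}f\,ds=O(e^{-\epsilon\mu})$, then $f=0$ on
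$[0,\epsilon]$. Indeed, $\int_0^\epsilon e^{\mu(\epsilon-s)}f\,ds$ is an
entire function of exponential type in $\mu$. It is bounded on the left
half-plane and on the positive axis. By the Phragm\'en--Lindel\"of
principle it is constant, and it tends to zero as $\mu\to-\infty$.

We apply this after pairing with test functions in $(r,\theta)$. It
follows that $u=0$ when $r>\epsilon^{-2}$ and $|t|\le r-a_*+\epsilon$.
Now we use (T) with $\Omega=\{r>r_2\}$ and $T=r_2-a_*+\epsilon$, where
$r_2$ is large. It gives $F=0$ for $r>a_*-\epsilon$, which contradicts
the definition of $a_*$.
\end{proof}

\section{The surface determined by its domains of influence}
\label{sec:algebra}

We work under the assumptions of Theorem \ref{thm:main}, in the normal
coordinates. Let $J$ and $\mathcal T$ be as in Section \ref{sec:low}. By
Theorem \ref{thm:asymptotics}, the coefficients of $\mathcal T$ belong to
$S^{-\infty}$. By (S2), the operator
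\[
U=\mathcal W_2\mathcal W_1^{-1}:L^2(M_1)\to L^2(M_2)
\]
is unitary and satisfies $UH_1=H_2U$.

\begin{lemma}\label{lem:decay}
For every $N$ there is $C_N$ such that, for $f$ in the domain of $H_1^2$,
\[
\norm{r^N(U-J)f}_{L^2(M_2)}\le C_N\norm{(1+H_1)^2f}_{L^2(M_1)} .
\]
\end{lemma}
\begin{proof}
By density we may assume that $f=\mathcal W_1a$, where $a$ has compact
support in $\lambda\in(0,\infty)$. Put
$f_j(\lambda)=(2\pi)^{-1/2}P_j(\lambda)a(\lambda)$. Then
$f=\int f_1\,d\lambda$ and $Uf=\int f_2\,d\lambda$.

The resolvent $(1+H_j)^{-1}$ maps $L^2$ to $L^\infty$, so
$B_j=r^{-2}(1+H_j)^{-1}$ is a Hilbert--Schmidt operator. Let $E_i$ be the
spectral projections of $H_j$ to disjoint Borel sets. For
$\varphi\in L^2(M_j)$,
\[
\sum_i\norm{B_jE_i\varphi}
\le\sum_i\norm{B_jE_i}_{HS}\norm{E_i\varphi}
\le\norm{B_j}_{HS}\norm\varphi .
\]
We take $\varphi=(1+H_j)^2\mathcal W_ja$. The inequality then bounds the
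total variation of the vector measure with density
$(1+\lambda^2)r^{-2}f_j(\lambda)$. Hence
\begin{equation}\label{eq:L1}
\int_0^\infty(1+\lambda^2)\norm{r^{-2}f_j(\lambda)}_{L^2}\,d\lambda
\le C\norm{(1+H_1)^2f}_{L^2}.
\end{equation}
By elliptic regularity, the integrand also bounds the $H^2$-norm of
$r^{-2}f_j(\lambda)$, up to a constant independent of $\lambda$.

Since $S_1(\lambda)=S_2(\lambda)$, the function
$v(\lambda)=f_2(\lambda)-Jf_1(\lambda)$ satisfies
\[
v(\lambda)\simeq0,\qquad
(H_2-\lambda^2)v(\lambda)=-\mathcal Tf_1(\lambda).
\]
We apply Lemma \ref{lem:carleman} with a large $\beta$ to a cut-off of
$v(\lambda)$. Then we multiply by $\kappa^{-\beta}$ and let $\kappa\to0$.
The coefficients of $\mathcal T$ decay rapidly, and so
\[
\norm{r^Nv(\lambda)}_{L^2}\le C_N\sum_{j=1,2}\norm{r^{-2}f_j(\lambda)}_{H^2},
\]
with $C_N$ independent of $\lambda>0$. The claim follows by integrating
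in $\lambda$ and using (\ref{eq:L1}).
\end{proof}

We denote the function $b_\tau$ of $M_j$ by $b^j_\tau$, and we identify
bounded functions with multiplication operators.

\begin{lemma}\label{lem:projections}
For $\tau\in C^\infty(Y)$ we have $U1_{M_1(\tau)}=1_{M_2(\tau)}U$.
Moreover, $U\varphi(b_\tau^1)=\varphi(b_\tau^2)U$ for every
$\varphi\in C_c(\R)$.
\end{lemma}
\begin{proof}
Let $f\in C_c^\infty(M_1)$ be supported in $\{b^1_\tau<0\}$, and put
$u_1(t)=\cos(t\sqrt{H_1})f$. Then
\[
u_2(t):=\cos(t\sqrt{H_2})Uf=Ju_1(t)+(U-J)u_1(t).
\]
The last term and its time derivatives are bounded, uniformly in $t$, in
every Sobolev space. By Lemma \ref{lem:decay} they are also bounded in
every space $r^{-N}L^2$. Interpolation and Sobolev embedding show that
this term decays rapidly on $\R\times M_2$.

By finite speed of propagation, $u_1=0$ on $\{|t|\le b^1_\tau+\epsilon\}$
for some $\epsilon>0$. By (\ref{eq:b}), $b_\tau^1-b_\tau^2\to0$ at
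infinity. Hence $Ju_1$ vanishes on $\{|t|\le b_\tau^2\}$ outside a
compact set. Theorem \ref{thm:support} now gives $Uf=0$ on $M_2(\tau)$.

Replacing $\tau$ by $\tau-a$, we see that $U$ maps
$L^2(\{b^1_\tau<a\})$ into $L^2(\{b^2_\tau\le a\})$ for every $a\in\R$.
Taking intersections, it maps $L^2(\{b^1_\tau\le a\})$ into
$L^2(\{b^2_\tau\le a\})$. The same argument applies to $U^{-1}$. Thus $U$
intertwines the spectral projections of $b_\tau^1$ and $b^2_\tau$, and
both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The functions $\varphi(b^j_\tau)$, with real $\varphi\in C_c(\R)$ and
$\tau\in C^\infty(Y)$, have compact support and no common zero. They
separate the points of $M_j$ by Lemma \ref{lem:separate}. By the
Stone--Weierstrass theorem they generate the algebra $C_0(M_j)$. Hence
Lemma \ref{lem:projections} shows that conjugation by $U$ is an
isomorphism of $C_0(M_1)$ onto $C_0(M_2)$. Such an isomorphism is induced
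by a homeomorphism $\Phi:M_1\to M_2$. It satisfies
\[
b^2_\tau\circ\Phi=b^1_\tau,\qquad
U1_\Omega=1_{\Phi(\Omega)}U\quad\text{for open }\Omega\subset M_1 .
\]

Let $\Omega,\Omega'\subset M_1$ be open, let $T=d_1(\Omega,\Omega')$, and
let $f\in C_c^\infty(\Phi(\Omega))$. Then $U^{-1}f$ vanishes outside
$\Omega$. So $\cos(t\sqrt{H_1})U^{-1}f$ vanishes on $\Omega'$ for
$|t|<T$. Applying $U$, we see that $\cos(t\sqrt{H_2})f$ vanishes on
$\Phi(\Omega')$ for $|t|<T$. By (T), $f$ vanishes at all points whose
distance from $\Phi(\Omega')$ is less than $T$. As $f$ is arbitrary,
$d_2(\Phi(\Omega),\Phi(\Omega'))\ge T$. We shrink $\Omega$ and $\Omega'$
to points, and then exchange the two surfaces. This shows that $\Phi$
preserves distances. By the Myers--Steenrod theorem it is a smooth
isometry.

Finally, $\Phi$ preserves $b_0$ and hence its gradient lines. Thus
$\Phi(r,\theta)=(r,\Theta(\theta))$ in the normal coordinates, for large
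$r$. By (\ref{eq:b}), $\tau\circ\Theta=\tau$ for all $\tau$, and so
$\Theta$ is the identity. The last claim of the theorem now follows from
(\ref{eq:asymptote}).
\end{proof}

\end{document}
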